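\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\depth}{depth}
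\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\begin{center}
{\Large\bf Non-commutative crepant resolutions of compound Du Val singularities\\
-- maximal modifications in every dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that any two maximal modification algebras of a compound Du Val
singularity of arbitrary dimension are related by a tilting module of projective
dimension at most one. Consequently all crepant resolutions of such a singularity,
commutative or not, are derived equivalent, as predicted by Van den Bergh. We also
show that the modifying generators of a given dimension and Dynkin type are cut out
of a single one by regular sequences, as conjectured by Enomoto for threefolds.
\end{abstract}

\section{Introduction}

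A singularity can be resolved by a scheme or by an algebra. Let $R$ be a complete
local normal Gorenstein domain. A reflexive $R$-module $M$ is called
\emph{modifying} if $\End_R(M)$ is maximal Cohen--Macaulay. If moreover $M\neq 0$
and $\End_R(M)$ has finite global dimension, then this algebra is a
\emph{non-commutative crepant resolution} (NCCR) of $R$. Van den Bergh has
conjectured that all crepant resolutions of $R$, commutative or not, are derived
equivalent \cite{V2,V3}. Iyama and Wemyss \cite{IW1} call a modifying module $M$
\emph{maximal} if every reflexive $Y$ such that $M\oplus Y$ is modifying lies in
$\add M$. The endomorphism rings of maximal modifying modules, the \emph{maximal
modification algebras}, play the role of minimal models.

In dimension three much is known. All NCCRs, and all maximal modification algebras,
are derived equivalent \cite{IR,IW1}. For compound Du Val threefolds the maximal
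modifying generators correspond to the minimal models \cite{W}, and the modifying
modules have been studied by means of Tits cones \cite{IW3}; see also \cite{BIKR}.
These results rest on the fact that a reflexive module over a threefold has depth at
least $\dim R-1$. In higher dimension there is a sufficient criterion for derived
equivalence \cite{IW2}, and there are comparisons within explicitly constructed
families of NCCRs \cite{SV,HLS,HH}. The difficulty is to control \emph{all} modifying
modules over a given ring.

In this article we do so for compound Du Val singularities of every dimension. We
call a complete local $\C$-algebra $R$ of dimension $d$ \emph{compound Du Val} (cDV)
if $R/(t_1,\dots,t_{d-2})$ is a Kleinian singularity for some regular sequence
$t_1,\dots,t_{d-2}$. The singular locus may have codimension two. Our main result
says that every modifying $R$-module has a two-term resolution by any given maximal
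one. Hence all maximal modification algebras of $R$ are derived equivalent, and they
turn out to be connected by mutation. This proves Van den Bergh's conjecture for cDV
singularities; we make no claim about the conjecture for other rings. Maximality is
not preserved by cutting down to dimension three, so the result is not a formal
consequence of the threefold case.

The main tool is the inequality
\[
\depth\Hom_R(M,N)\ \geq\ d-1
\]
for any two modifying modules $M$ and $N$. To prove it we regard $R$ as a family of
surfaces. After a finite base change the family has a simultaneous resolution. Along
a generic arc in the base we then find a two-term resolution, and rigidity spreads it
over the whole base. Obtaining two-term resolutions from approximations is a
technique of cluster tilting theory \cite{KR,KZ,ZZ}, carried over to modifying
modules on threefolds in \cite{IW1}.

Reduction modulo regular sequences has recently been studied by Enomoto \cite{En}.
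He conjectures that the isolated cDV threefolds of a fixed contracted Dynkin type,
each with a maximal modifying generator, are such reductions of one Gorenstein ring
with one maximal modifying generator \cite[Conjecture 8.10]{En}. We prove this in
every dimension and without assuming the singularity to be isolated. The universal
families themselves are classical \cite{P,KM}, and their modules and algebras have
been studied in \cite{CM,Ka}. What has to be added is that every modifying generator
comes from geometry; for maximal ones on threefolds this is due to Wemyss \cite{W}.
\bigskip

The sections are arranged in the following way.

Section 2 translates modifying modules into vector bundles, which behave well under
base change, and then proves the depth inequality, Theorem \ref{depth}.

Section 3 deduces the main result, Theorem \ref{main}.

Section 4 passes from modules to schemes. It contains Van den Bergh's conjecture for
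cDV singularities (Theorem \ref{vdb}), Enomoto's conjecture (Theorem
\ref{universal}) and a formula for the number of summands.

Section 5 shows by examples what happens when the assumptions are dropped.

\section{Vector bundles and their homomorphisms}

Modules are finitely generated. The number of pairwise non-isomorphic indecomposable
summands of an object $M$ is denoted by $|M|$.

\subsection{Deformations and modifying bundles}

Fix a Kleinian singularity $R_0=\C[[z_1,z_2,z_3]]/(F_0)$ whose Dynkin diagram has $n$
vertices. It has $n+1$ indecomposable maximal Cohen--Macaulay modules, and the same
holds over any algebraically closed extension field of $\C$ \cite{AV}.

By a \emph{base} we mean a complete noetherian local domain $(S,\m)$ with a fixed
algebraically closed coefficient field $\kappa\supseteq\C$. Maps of bases are local
$\C$-algebra homomorphisms respecting the coefficient fields. A \emph{deformation}
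over $S$ is a ring $R=S[[z_1,z_2,z_3]]/(F)$ with $F\equiv F_0$ modulo $\m$. Thus the
cDV singularities of dimension $d$ are the deformations, of the various $R_0$, over
$\C[[t_1,\dots,t_{d-2}]]$.

Choose $x,y$ in the ideal of $R$ generated by the $\partial F/\partial z_i$, such that
their images in $R/\m R$ form a system of parameters. Put
\[
P=S[[x,y]],\qquad U=\Spec R\setminus V(x,y),
\]
and let $\n$ be the maximal ideal of $P$. Then $R$ is a free $P$-module of finite
rank, and $\Hom_P(R,P)\cong R$. We write $\Gamma$ for sections over $U$. Since
$\Gamma(\cO_U)=R$, the scheme $U$ is connected. It is quasi-affine, so all vector
bundles on it are generated by global sections. For bundles $M,N$ we write
$\Hom(M,N)=\Gamma(\sHom(M,N))$.

For a map of bases $S\to S'$ we put $P'=S'[[x,y]]$ and $R'=R\otimes_PP'$, and we mark
pullbacks with a prime. For the map $S\to\kappa$ we use the index $0$ instead.

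A bundle $G$ on $U$ may be viewed as a bundle on $\Spec P\setminus V(x,y)$. This is
compatible with duals, since $\Hom_P(R,P)\cong R$. We say that $G$ is
\emph{$P$-free} if it becomes trivial there, or equivalently if $\Gamma(G)$ is a free
$P$-module. This property passes to summands, duals and base changes.

Extend $G^\vee$ to a $P$-module, choose a presentation, and let
$\varphi:P^a\to P^b$ be its transpose. The presentation is locally split away from
$V(x,y)$. Hence $\Gamma(G')=\Ker\varphi'$ for every base change. In particular,
$\Gamma(G)$ is finitely generated, and bundles on $U$ form a Krull--Schmidt category.

\begin{lem}\label{flat}
(a) The bundle $G$ is $P$-free if and only if $\Gamma(G)\to\Gamma(G_0)$ is
surjective, if and only if $\Coker\varphi$ is flat over $S$.

(b) We have $\pd_P\Gamma(G)\leq 1$ if and only if $\Img\varphi$ is flat over $S$.
\end{lem}

\begin{proof}
We use the local criterion of flatness, and the fact that an $S$-flat $P$-module $C$
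has the same projective dimension as $C/\m C$ has over $P_0=\kappa[[x,y]]$.

(a) If $G$ is $P$-free, the restriction map is surjective. Its cokernel is
$\Tor_1^S(\Coker\varphi,\kappa)$, so surjectivity implies flatness. Flatness gives
$\pd_P\Coker\varphi\leq 2$, and then $\Ker\varphi$ is free.

(b) The module $\Img\varphi$ is flat if and only if $\Gamma(G)/\m\Gamma(G)\to P_0^a$
is injective. In that case $\Gamma(G)$ is flat and its closed fibre has projective
dimension at most one. Conversely, let $0\to P^c\to P^e\to\Gamma(G)\to 0$ be exact.
This sequence is locally split away from $V(x,y)$, so it stays exact modulo $\m$.
Thus $\Gamma(G)/\m\Gamma(G)$ has no non-zero submodule of finite length. Its map to
$P_0^a$ is injective on the punctured spectrum, and hence injective.
\end{proof}

Both properties descend. The proof uses Hironaka's description of flatness by
standard monomials \cite{Hi}.

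\begin{lem}\label{descent}
Let $S\to S'$ be an injective map of bases.

(a) If $G'$ is $P'$-free, then $G$ is $P$-free.

(b) Suppose that $S$ is normal and $S'$ is finite over $S$. If
$\pd_{P'}\Gamma(G')\leq 1$, then $\pd_P\Gamma(G)\leq 1$.
\end{lem}

\begin{proof}
Let $Q\subseteq P^c$ be a submodule, with image $Q_0$ in $P_0^c$. List the monomials
$x^iy^je_l$ of $P_0^c$ in order of increasing degree. Call a monomial standard if it
is not the lowest term of an element of $Q_0$. This notion does not change when
$\kappa$ is extended. Let $L\subseteq P^c$ consist of the series, with coefficients
in $S$, that involve standard monomials only. Then $P_0^c=Q_0\oplus L/\m L$, and so
$P^c=Q+L$ by completeness.

We claim that $P^c/Q$ is $S$-flat if and only if $Q\cap L=0$. If $Q\cap L=0$, then
$P^c/Q\cong L$ is a product of copies of $S$, hence flat. If $P^c/Q$ is flat, then
$0\to Q\cap L\to L\to P^c/Q\to 0$ stays exact modulo $\m$. So $Q\cap L=\m(Q\cap L)$,
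which is contained in $\bigcap_i\m^iL=0$.

(a) Take $Q=\Img\varphi$. By Lemma \ref{flat}(a) and the claim,
$\Img\varphi'\cap L'=0$. As $P\to P'$ is injective, $Q\cap L=0$. So $\Coker\varphi$
is flat.

(b) Here $P'=P\otimes_SS'$. The normalised trace is an $S$-linear retraction
$\rho:S'\to S$, and it extends coefficientwise to a $P$-linear map $P'\to P$. Form
$L'\subseteq P'^a$ and $L\subseteq P^a$ with the standard monomials of
$\Ker\varphi'$. By Lemma \ref{flat}(b) and the claim, $P'^a=\Ker\varphi'\oplus L'$.
The map $\rho$ sends $\Ker\varphi'$ into $\Ker\varphi$ and $L'$ into $L$. Hence
$P^a=\Ker\varphi\oplus L$, and $\Img\varphi\cong L$ is flat.
\end{proof}

\begin{defn}
A vector bundle $M$ on $U$ is called {\em modifying} if $\sEnd(M)$ is $P$-free. It is
called {\em complete} if in addition $|M|=n+1$.
\end{defn}

\begin{lem}\label{basic}
(a) A modifying bundle $M$ stays modifying under base change, and
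$|M'|=|M|\leq n+1$. If $M\oplus N$ is modifying and $M'\cong N'$, then $M\cong N$.

(b) If $R$ is cDV, then $\Gamma$ identifies modifying bundles with modifying
$R$-modules.
\end{lem}

\begin{proof}
(a) We have $\End(M')=\End(M)\otimes_PP'$. The summands of $M$ and their isomorphism
classes are determined by the finite dimensional algebra $\End(M)/\n\End(M)$, which
changes only by extension of the algebraically closed field $\kappa$. Bundles on
$U_0$ are the same as maximal Cohen--Macaulay modules over the closed fibre, so
$|M_0|\leq n+1$.

(b) By the choice of $x$ and $y$, the scheme $U$ is regular. Its complement has
codimension two, so $R$ is normal and reflexive modules are determined by their
restrictions to $U$. Over a regular local ring, a reflexive module with free
endomorphism ring is free \cite[Theorem 4.4]{AG}. So modifying modules are locally
free on $U$. Finally, an $R$-module is maximal Cohen--Macaulay if and only if it is
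free over $P$.
\end{proof}

Examples come from partial resolutions. For $I\subseteq\{1,\dots,n\}$ let $X_I$ be
obtained from the minimal resolution of $\Spec R_0$ by contracting the exceptional
curves not indexed by $I$. By \cite{AV,V1} it carries a globally generated tilting
bundle $T_I=\cO\oplus\bigoplus_{i\in I}T_i$ with the following properties. The line
bundle $\det T_i$ has degree $\delta_{ij}$ on the $j$-th curve, $H^0(T_i)$ is the
indecomposable maximal Cohen--Macaulay module attached to the vertex $i$, and
$\End(T_I)=\End_{R_0}(H^0(T_I))$.

Let $\kappa=\C$. A \emph{model of type $I$} of $R$ is a projective $R$-scheme $X$,
flat over $S$, whose closed fibre over $S$ is $X_I$. Since $H^1(\cO_{X_I})=0$, we have
$H^0(\cO_X)=R$, and the higher cohomology of $\cO_X$ vanishes. The fibres of
$X\to\Spec R$ have dimension at most one.

\begin{lem}\label{model}
Let $\kappa=\C$.

(a) On a model $X$ of type $I$, the bundle $T_I$ extends to a tilting bundle $T$,
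uniquely up to isomorphism. The module $M_X=H^0(X,T)$ is a modifying bundle with
closed fibre $H^0(T_I)$, and $\End(T)=\End(M_X)$.

(b) There is a base $S'\supseteq S$, finite over $S$, over which a complete modifying
bundle exists.
\end{lem}

\begin{proof}
(a) As $\Ext^i(T_I,T_I)=0$ for $i>0$, there is a unique formal extension, and it is
algebraic by Grothendieck's existence theorem. The bundle $T$ is globally generated,
has $\cO_X$ as a summand, has ample determinant, and satisfies $H^1(T^\vee)=0$. Such
a bundle is tilting \cite[Section 3.2]{V1}.

By cohomology and base change, $M_X$ and $\End(T)$ are $S$-flat with closed fibres
$H^0(T_I)$ and $\End(T_I)$. So both are free over $P$, and $M_X$ is given by a matrix
factorisation of $F$. The $\partial F/\partial z_i$ annihilate its stable endomorphism
ring, so $M_X$ is locally free on $U$. All endomorphisms of its closed fibre lift to
$T$. Hence $M_X$ is modifying by Lemma \ref{flat}(a). The map $\End(T)\to\End(M_X)$ of
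free $P$-modules is bijective modulo $\m$, and thus bijective.

(b) The semiuniversal deformation of $R_0$ has a simultaneous resolution after a
finite surjective base change \cite{Br,A}. Pull this back to $S$, and pass to an
irreducible component $\Spec S'$ that dominates $\Spec S$. We obtain a model of type
$\{1,\dots,n\}$ over $S'$, to which (a) applies.
\end{proof}

\subsection{Rigid maps}

Let $M\neq 0$ be a modifying bundle over any base, and put $\Lambda=\End(M)$. A map
$f:A\to B$ in $\add M$ is called \emph{rigid} if $\rk A\leq\rk B$ and
\[
D_f:\End(A)\oplus\End(B)\to\Hom(A,B),\qquad (a,b)\mapsto bf-fa,
\]
is surjective. We regard $f$ as a complex in degrees $-1$ and $0$ in the homotopy
category $K^b(\add M)\simeq K^b(\mathrm{proj}\,\Lambda)$. Surjectivity of $D_f$ means
$\Hom(f,f[1])=0$. Rigidity is preserved by base change.

Tilting modules and partial tilting modules will always have projective dimension at
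most one.

\begin{lem}\label{coker}
Let $f:A\to B$ be rigid.

(a) The map $f$ is the inclusion of a subbundle. Its cokernel $N$ is a modifying
bundle, and $\End(N)=\End_{K^b}(f)$.

(b) The bundle $N$ is a summand of a modifying bundle $N^+$ with $|N^+|=|M|$.
\end{lem}

\begin{proof}
(a) At a point $z\in U$, the cokernel of $D_f$ on the fibres is
$\Hom(\Ker f(z),\Coker f(z))$. It vanishes, so $f(z)$ has maximal rank and is
injective. Hence the complex of $P$-free bundles
\[
\sHom(B,A)\to\sEnd(A)\oplus\sEnd(B)\xrightarrow{D_f}\sHom(A,B)
\]
has cohomology $\sEnd(N)$, in the middle. The second map splits over $P$, being
surjective on global sections. Under the trace pairings the first map is, up to sign,
dual to the second, so it splits too. Thus $\sEnd(N)$ is $P$-free, and $\End(N)$ is
the cohomology of the complex of global sections.

(b) The $\Lambda$-module $X=\Coker\Hom(M,f)$ is partial tilting. Bongartz's universal
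extension $0\to\Lambda\to Y\to X^m\to 0$ gives a tilting module $X\oplus Y$, which has
$|\Lambda|$ non-isomorphic indecomposable summands; see \cite{IR,AI}. A projective
resolution of $X\oplus Y$ of length one corresponds to a rigid map having $f$ as a
summand. Now apply (a) to this map.
\end{proof}

The next lemma is the usual open orbit argument, compare \cite{DK}.

\begin{lem}\label{orbit}
Let $A,B\in\add M$. Any two rigid maps $A\to B$ are conjugate under automorphisms of
$A$ and $B$. If there is one, then a map is rigid if and only if its residue class
lies in a certain dense open subset of $\Hom(A,B)/\n\Hom(A,B)$. For any map of bases
$S\to S'$, each rigid map $A'\to B'$ is conjugate to the pullback of a rigid map
$A\to B$.
\end{lem}

\begin{proof}
The unit groups of $\End(A)/\n\End(A)$ and $\End(B)/\n\End(B)$ act on the finite
dimensional space $H=\Hom(A,B)/\n\Hom(A,B)$. By Nakayama's lemma, $D_f$ is surjective
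if and only if the orbit of the class of $f$ is open. There is at most one open
orbit, and units lift. So given rigid maps $f$ and $g$, we may assume $f\equiv g$
modulo $\n^j$ for some $j\geq 1$. Write $g-f=bf-fa$ with $a$ and $b$ zero modulo
$\n^j$. Then $(1+b)f(1+a)^{-1}\equiv g$ modulo $\n^{j+1}$. Repeating this and passing
to the limit shows that $f$ and $g$ are conjugate.

The corresponding space over $S'$ is $H\otimes_\kappa\kappa'$. A non-empty open subset
of it meets $H$, which gives the last assertion.
\end{proof}

For threefolds, the following lemma is essentially contained in
\cite[Section 4]{IW1}.

\begin{lem}\label{approx}
Let $N$ be a modifying bundle with $\pd_P\Hom(M,N)\leq 1$. Let $\pi:B\to N$ be a right
$\add M$-approximation, with kernel $f:K\to B$. Then $\pi$ is an epimorphism of
bundles, $M\oplus K$ is modifying, and $f$ is a rigid map in $\add(M\oplus K)$.
\end{lem}

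\begin{proof}
The map $\pi$ is an epimorphism because $\sHom(M,N)$ is globally generated. The exact
sequence
\[
0\to\Hom(M,K)\to\Hom(M,B)\to\Hom(M,N)\to 0
\]
shows that $\sHom(M,K)$ is $P$-free. So is its dual $\sHom(K,M)$.

Let $Z\subseteq\sEnd(B)$ be the subbundle of endomorphisms preserving $K$. There is an
exact sequence
\[
0\to\sHom(B,K)\to Z\to\sEnd(N)\to 0.
\]
Endomorphisms of $N$ lift to $B$, and $\sEnd(N)$ is $P$-free. Therefore this sequence
splits over $P$, and $Z$ is $P$-free.

The annihilator $Z^\perp$ of $Z$ under the trace pairing consists of the $b$ with
$bf=0$ and $\pi b=0$. The dual sequence therefore ends with the map
\[
\sEnd(B)/Z^\perp\to\sHom(K,B),\qquad b\mapsto bf,
\]
and this map also splits over $P$. So any $u\in\Hom(K,B)$ comes from a global section
$\beta$ of $\sEnd(B)/Z^\perp$. The composite $\pi\beta$ is a well-defined map $B\to N$
with $\pi\beta f=\pi u$. As $\pi$ is an approximation, $\pi\beta=\pi b$ for some
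$b\in\End(B)$. Then $bf-u$ factors through $f$, so $u$ lies in the image of $D_f$.

We have obtained an exact sequence
\[
0\to\Gamma(Z)\to\End(K)\oplus\End(B)\xrightarrow{D_f}\Hom(K,B)\to 0.
\]
Its outer terms are free over $P$, and hence so is $\End(K)$.
\end{proof}

\subsection{The depth of a module of homomorphisms}

\begin{thm}\label{depth}
Let $R$ be a cDV singularity of dimension $d$, and let $M,N$ be modifying
$R$-modules. Then $\depth\Hom_R(M,N)\geq d-1$.
\end{thm}

\begin{proof}
We have to show $\pd_P\Hom(M,N)\leq 1$. By Lemmas \ref{model}(b) and
\ref{descent}(b), it is enough to prove this for modifying bundles over a base $S$
over which a complete modifying bundle exists. Let $V$ be any such bundle.

\medskip
{\bf Claim (1).} There is an injective map of bases $S\to S'=\kappa'[[t]]$.

The ring $S$ is finite over a subring $\kappa[[s_1,\dots,s_r]]$. Let $\kappa'$ be the
algebraic closure of the rational function field $\kappa(w_1,\dots,w_r)$. Then
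$s_i\mapsto w_is$ embeds this subring into $\kappa'[[s]]$. By Puiseux's theorem the
embedding extends to an embedding of $S$ into $\kappa'[[s^{1/e}]]$ for some $e$.

\medskip
{\bf Claim (2).} There is a rigid map $f:A\to B$ in $\add V$ with cokernel $N$, such
that $\Coker\Hom(V',f')\cong\Hom(V',N')$.

The ring $P'$ is regular of dimension three and $\Hom(V',N')$ is reflexive. So it has
projective dimension at most one, and Lemma \ref{approx} applies to $V'$ and $N'$. As
$|V'|=n+1$, the kernel of the approximation lies in $\add V'$ by Lemma
\ref{basic}(a). Thus $N'$ is the cokernel of a rigid map in $\add V'$, and the
resulting short exact sequence stays exact under $\Hom(V',-)$.

Every object of $\add V'$ is the pullback of an object of $\add V$. So by Lemma
\ref{orbit} we may take this rigid map to be $f'$, for a rigid map $f$ in $\add V$.
Put $N_1=\Coker f$. Then $(N\oplus N_1)'\cong N'\oplus N'$ is modifying. By Lemma
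\ref{descent}(a) the bundle $N\oplus N_1$ is modifying, and Lemma \ref{basic}(a) gives
$N\cong N_1$.

\medskip
{\bf Claim (3).} We have $\pd_P\Hom(V,N)\leq 1$.

Put $C=\Coker\Hom(V,f)$. Then $\pd_PC\leq 1$, and $C$ restricts to $\sHom(V,N)$ on
$U$. To prove $C=\Hom(V,N)$ it suffices to show $\depth C_\p\geq 2$ for every prime
$\p$ of $P$ containing $x$ and $y$.

The non-free locus of $C$ is the support of $D=\Ext^1_P(C,P)$. It lies in $V(x,y)$,
so $D$ is finite over $S$. Since $D$ is the cokernel of the transpose of
$\Hom(V,f)$, Claim (2) gives
\[
D\otimes_SS'\cong\Ext^1_{P'}(\Hom(V',N'),P').
\]
This module has finite length, because reflexive $P'$-modules are free in codimension
two. As $S\to S'$ is injective, $D$ is annihilated by some $s\neq 0$ in $S$.

If $s\notin\p$, then $C_\p$ is free, and so has depth at least two. If $s\in\p$, then
$x,y,s$ is a regular sequence in $P_\p$, and the Auslander--Buchsbaum formula gives
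$\depth C_\p\geq 2$.

\medskip
Finally, apply Claim (2) to $M$ in place of $N$. By Lemma \ref{coker}(b), $M$ is a
summand of a complete modifying bundle $M^+$. Claim (3) for $V=M^+$ proves the
theorem.
\end{proof}

\section{Maximal modification algebras}

We recall the mutation of \cite{IW1}. Let $N=N_1\oplus N_2$ be modifying, with $N_1$
indecomposable. Its \emph{left mutation} at $N_1$ is $N_1^\sharp\oplus N_2$, where
$N_1^\sharp$ is the reflexive hull of the cokernel of a minimal left
$\add N_2$-approximation of $N_1$.

\begin{thm}\label{main}
Let $R$ be a cDV singularity of any dimension. Then every modifying module is a
summand of a maximal one. Let $M$ be a maximal modifying module and
$\Lambda=\End_R(M)$. For every modifying module $N$ the following hold.
\begin{enumerate}
\item There is a rigid map $f:A\to B$ in $\add M$ and an exact sequence
\[
0\to\Hom_R(M,A)\to\Hom_R(M,B)\to\Hom_R(M,N)\to 0.
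\]
Thus $\Hom_R(M,N)$ is a partial tilting $\Lambda$-module with endomorphism ring
$\End_R(N)$.
\item We have $|N|\leq|M|$. Equality holds if and only if $N$ is maximal, if and only
if $\Hom_R(M,N)$ is a tilting module. In particular, all maximal modification
algebras of $R$ are derived equivalent.
\item If $M$ and $N$ are basic and $N$ is maximal, then $N$ is obtained from $M$ by
finitely many left mutations.
\end{enumerate}
\end{thm}

\begin{proof}
We identify modifying modules with modifying bundles. The bound in Lemma
\ref{basic}(a) shows that each of them is a summand of a maximal one.

(1) By Theorem \ref{depth} we may apply Lemma \ref{approx} to $M$ and $N$. By
maximality, the kernel of the approximation lies in $\add M$. The endomorphism ring is
given by Lemma \ref{coker}(a).

(2) By (1) and Lemma \ref{coker}(b), $N$ is a summand of a modifying module $N^+$ with
$|N^+|=|M|$. So $|N|\leq|M|$, with equality if $N$ is maximal. Conversely, let
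$|N|=|M|$ and let $N\oplus Y$ be modifying. Then $|N\oplus Y|\leq|M|$ forces
$Y\in\add N$. Finally, a partial tilting module is tilting if and only if it has
$|\Lambda|$ non-isomorphic indecomposable summands.

(3) For silting objects of $K^b(\add M)$, write $g\geq h$ if $\Hom(g,h[i])=0$ for all
$i>0$. By (2) the complex $f$ is silting, and $M\geq f\geq M[1]$. We first show that
there are only finitely many basic silting objects $g$ with $M\geq g\geq f$.

Such an object is represented by a radical map $g:A_g\to B_g$. At each point $z\in U$,
the vanishing of $\Hom(g,f[1])$ gives $\Hom(\Ker g(z),\Coker f(z))=0$. So $g(z)$ is
injective and $g$ is rigid. Let $L$ be its cokernel. Put
\[
C_g=\Coker\Hom(M_0,g_0),\qquad C_f=\Coker\Hom(M_0,f_0).
\]
These are tilting modules over $\Lambda_0=\End(M_0)$, and $\Ext^1(C_g,C_f)=0$. Hence
$C_f$ is generated by $C_g$.

The module $C_g$ has projective dimension at most one over $P_0$, so it is a submodule
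of finite colength of $\Hom(M_0,L_0)$. Every $\Lambda_0$-map $C_g\to\Hom(M_0,L_0)$ is
induced by an endomorphism of $L_0$. By Lemma \ref{coker}(a) it is induced by an
endomorphism of $g_0$, so its image lies in $C_g$. Consequently $C_g$ contains the sum
of the images of all maps $C_f\to\Hom(M_0,L_0)$. This sum has finite colength, because
$\sHom(N_0,L_0)$ is globally generated on $U_0$.

The bundle $L_0$ is basic, so there are only finitely many possibilities for it. Thus
the colength of $C_g$ is bounded independently of $g$, and so is its number of
generators. This leaves finitely many possibilities for $B_g$, and then for $A_g$, as
$\rk A_g\leq\rk B_g$. By Lemma \ref{orbit} there are finitely many $g$.

If $g\geq f$ and $g\not\cong f$, then some irreducible left silting mutation $h$ of
$g$ satisfies $g>h\geq f$ \cite[Proposition 2.36]{AI}. By the finiteness just proved,
a finite sequence of such mutations leads from $M$ to $f$. By Lemma \ref{coker}(a),
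taking cokernels on $U$ preserves the approximations that define these mutations. It
turns the exchange triangles into short exact sequences of bundles. So it turns the
silting mutations into left mutations of modifying modules.
\end{proof}

\begin{cor}\label{nccr}
If a cDV singularity has an NCCR, then its NCCRs are precisely its maximal
modification algebras. Any two of them are derived equivalent.
\end{cor}

\begin{proof}
A module giving an NCCR is maximal \cite[Proposition 4.5]{IW1}, and tilting preserves
finiteness of the global dimension.
\end{proof}

\section{More on modifying generators}

In this section $R$ is cDV and $S=\C[[t_1,\dots,t_{d-2}]]$. A modifying module $M$
with $R\in\add M$ is called a \emph{modifying generator}. It is maximal
Cohen--Macaulay. If it is basic, then $M/\m M\cong H^0(T_I)$ for a unique $I$, and we
call $(R_0,I)$ the \emph{type} of $(R,M)$ with respect to $t_1,\dots,t_{d-2}$. Since
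$R$ is a modifying module, maximal modifying generators exist.

\subsection{Crepant resolutions}

\begin{prop}\label{geom}
Every basic modifying generator $M$ of type $(R_0,I)$ is isomorphic to $M_X$ for a
model $X$ of type $I$.
\end{prop}

\begin{proof}
Put $r=\rk M$ and $L=\det T_I$. Let $J$ be the image of $\bigwedge^rM$ in
$\Gamma(\det M)$. For $m\geq 1$, the image of $\bigwedge^{mr}(M^{\oplus m})$ in
$\Gamma((\det M)^{\otimes m})$ is $J^m$. We will show that $J^m$ is $S$-flat with
closed fibre $H^0(L^m)$.

As $T_I$ is globally generated, $mr-1$ general sections of $T_I^{\oplus m}$ are
independent at every point of the exceptional fibre, and hence everywhere. They give an
exact sequence
\[
0\to\cO^{mr-1}\to T_I^{\oplus m}\to L^m\to 0.
\]
Since $T_I$ is tilting and $\Ext^1(L^m,L^m)=0$, the induced map
$f_0:R_0^{mr-1}\to M_0^{\oplus m}$ is rigid. Its cokernel, as a map of modules, is
$H^0(L^m)$. Lift it to $f=(s_1,\dots,s_{mr-1}):R^{mr-1}\to M^{\oplus m}$, which is
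rigid by Nakayama's lemma.

The cokernel of the module map $f$ is $S$-flat with closed fibre $H^0(L^m)$. It has
projective dimension at most one over $P$, so it embeds into its module of sections
over $U$. This identifies it with
\[
C=\{s_1\wedge\dots\wedge s_{mr-1}\wedge v\mid v\in M^{\oplus m}\}\subseteq J^m.
\]
By Lemma \ref{orbit}, any other rigid map $R^{mr-1}\to M^{\oplus m}$ has the form
$bfa^{-1}$. The determinants of $a$ and $b$ are units of $R$, so this map gives the
same submodule $C$. Now let $u=(u_i)$ be any map $R^{mr-1}\to M^{\oplus m}$. Then
$f+\lambda u$ is rigid for all but finitely many $\lambda\in\C$. Comparing
coefficients of $\lambda^{mr-1}$ shows that $u_1\wedge\dots\wedge u_{mr-1}\wedge v$
lies in $C$ for all $v$. Hence $C=J^m$.

So $\bigoplus_{m\geq 0}J^m$ is an $S$-flat domain. Restriction to $U_0$ identifies its
closed fibre with the algebra $\bigoplus_mH^0(L^m)$. As $L$ is ample,
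$X=\Proj\bigoplus_mJ^m$ is a model of type $I$.

Choose an epimorphism $R^c\to M$. By the Pl\"ucker embedding, $X$ is the closure of
the section defined by $M|_U$ in the Grassmannian of rank $r$ quotients of $R^c$. So
$M\otimes_R\cO_X$ has a locally free quotient $T$ of rank $r$. Its restriction to
$X_I$ is $M_0\otimes\cO_{X_I}$ modulo torsion, which is $T_I$. The map
$M\to H^0(X,T)=M_X$ of free $P$-modules is bijective modulo $\m$, hence bijective.
\end{proof}

By a \emph{crepant resolution} we mean a projective birational morphism
$Y\to\Spec R$, with $Y$ regular, such that a generator of $\omega_R$ generates
$\omega_Y$. The following is a form of inversion of adjunction.

\begin{lem}\label{crepant}
The crepant resolutions of $\Spec R$ are precisely the regular models.
\end{lem}

\begin{proof}
A model $X$ is Gorenstein and birational to $\Spec R$. Its canonical sheaf extends the
trivial bundle $\omega_{X_I}$, so it is trivial. Its sections are $\omega_R$ by
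duality. Thus a regular model is a crepant resolution.

Conversely, let $Y$ be a crepant resolution. Put $R^j=R/(t_1,\dots,t_j)$ and
$Y^j=Y\times_RR^j$. The rings $R^j$ are normal. They have rational singularities,
since this property lifts from a Cartier divisor; see \cite{El}, and \cite{Mu} for
excellent $\mathbb{Q}$-algebras. Hence a generator $\eta_j$ of $\omega_{R^j}$ extends
to a section of the canonical sheaf of every integral scheme proper and birational
over $R^j$.

We show by induction that $Y^j$ is integral, Gorenstein and birational to
$\Spec R^j$, and that $\eta_j$ generates its canonical sheaf. Assume this for $j-1$.
Then $Y^j$ is a Cartier divisor on $Y^{j-1}$, so it is Gorenstein. It is connected, as
the closed fibre of $Y\to\Spec R$ is connected. It has a unique component $Z$
birational to $\Spec R^j$, and it is reduced at the generic point of $Z$. By
adjunction, $\omega_{Y^j}$ has a generator $\sigma$ that agrees with $\eta_j$ at this
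point. The extension of $\eta_j$ to
\[
\omega_Z=\sHom(\cO_Z,\omega_{Y^j})\subseteq\omega_{Y^j}
\]
has the form $h\sigma$. The function $h$ is $1$ at the generic point of $Z$ and $0$ at
all other generic points. There are no embedded points, so $h$ is idempotent. Hence
$h=1$ and $Y^j=Z$.

It follows that $Y$ is flat over $S$. The section $\eta_{d-2}$ extends to the
normalisation of the surface $Y^{d-2}$, so the conductor is trivial. Thus $Y^{d-2}$ is
normal and crepant over $R_0$, which means that it is some $X_I$.
\end{proof}

\begin{thm}\label{vdb}
A cDV singularity of any dimension has a crepant resolution if and only if it has an
NCCR. All its crepant resolutions, commutative or not, are derived equivalent.
\end{thm}

\begin{proof}
By Lemma \ref{model}(a), a model $X$ is derived equivalent to $\End_R(M_X)$. So $X$ is
regular if and only if this algebra is an NCCR. By Lemma \ref{crepant}, every crepant
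resolution is therefore derived equivalent to an NCCR. All NCCRs are derived
equivalent by Corollary \ref{nccr}.

Suppose that an NCCR exists. By the same corollary, a basic maximal modifying
generator gives an NCCR. The model attached to it by Proposition \ref{geom} is then
regular.
\end{proof}

\subsection{Universal modifying generators}

\begin{thm}\label{universal}
Fix a type $(R_0,I)$ and an integer $d\geq 2$. There are a complete local normal
Gorenstein domain $\cR$ and a maximal modifying generator $\cM$ over it, giving an
NCCR, with the following properties. Let $R$ be any cDV singularity of dimension $d$,
and let $M$ be a basic modifying generator of type $(R_0,I)$.
\begin{enumerate}
\item There is a regular sequence $\mathbf{a}$ in $\cR$ such that
\[
R\cong\cR/(\mathbf{a}),\qquad M\cong\cM/\mathbf{a}\cM,\qquad
\End_R(M)\cong\End_{\cR}(\cM)/(\mathbf{a}).
\]
\item If $M$ is maximal, then $(-\otimes_{\cR}R)^{**}$ maps the isomorphism classes of
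modifying $\cR$-modules onto those of modifying $R$-modules, and it preserves and
reflects maximality. This map is bijective if $R$ is regular in codimension two.
\end{enumerate}
\end{thm}

For $d=3$ and $M$ maximal, part (1) gives the universal pair conjectured in
\cite{En}.

\begin{proof}
We first recall the versal deformation of $X_I$ \cite{BW,P,KM}. The surface $X_I$ has
isolated hypersurface singularities, and $H^2$ vanishes on its coherent sheaves. So
its deformations are unobstructed, and its first order deformations surject onto those
of its singular points. Hence there is a versal formal deformation over a power series
ring $\cS_1=\C[[w_1,\dots,w_e]]$.

Since $H^1(\cO_{X_I})=0$, the global functions on this formal scheme form a
deformation $\cR_1$ of $R_0$. An ample line bundle on $X_I$ extends, so the formal
scheme is the completion of a model $\cX$ of $\cR_1$. By the surjectivity just
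mentioned, the local equation of $\cX$ at a singular point of $X_I$ has a non-zero
linear term in the $w_i$. Thus $\cX$ is regular, and $M_{\cX}$ gives an NCCR of
$\cR_1$.

Write $t=(t_1,\dots,t_{d-2})$, and put
\[
\cS=\cS_1[[t]],\qquad \cR=\cR_1[[t]],\qquad \cM=M_{\cX}\otimes_{\cR_1}\cR.
\]
Then $\cR$ is cDV. The module $\cM$ gives an NCCR, and so it is maximal.

(1) By Proposition \ref{geom}, $M\cong M_X$ for a model $X$ of type $I$. By versality
there is a map $\psi:\cS_1\to S=\C[[t]]$ such that $X$ is the pullback of $\cX$, first
formally and then algebraically by Grothendieck's existence theorem. By cohomology and
base change and the uniqueness in Lemma \ref{model}(a), the pair $(R,M)$ is the
pullback of $(\cR_1,M_{\cX})$.

Extend $\psi$ to $\cS\to S$ by $t_j\mapsto t_j$. This map is surjective, and its
kernel is generated by the regular sequence $a_i=w_i-\psi(w_i)$. The sequence is
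regular in $\cR$ by flatness. The pair $(R,M)$ is the pullback of $(\cR,\cM)$ along
$\cS\to S$, and the three isomorphisms follow.

(2) The map in question is the pullback of modifying bundles along $\cS\to S$. By
Theorem \ref{main}(1), the modifying bundles on the two sides are the cokernels of the
rigid maps in $\add\cM$ and in $\add M$, respectively. So the map is surjective by
Lemma \ref{orbit}. It preserves the number of non-isomorphic summands. Hence it
preserves and reflects maximality, by Theorem \ref{main}(2).

Let $R$ be regular in codimension two, and let $f$ be a rigid map in $\add M$ with
cokernel bundle $N$. The module $M$ is free at all primes of height at most two. The
first step in the proof of Lemma \ref{coker} shows that $f$ splits at these primes. So
$\Coker\Hom(M,f)$ is free over $P$ in codimension two and has projective dimension at
most one. It is therefore reflexive, and equals $\Hom(M,N)$. Thus, if $f$ is radical,
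its source and target are determined by $N$.

Radical maps in $\add\cM$ pull back to radical maps. So two radical rigid maps in
$\add\cM$ whose cokernels have isomorphic pullbacks have the same source and target.
They are conjugate by Lemma \ref{orbit}. This proves injectivity.
\end{proof}

\subsection{The number of summands}

\begin{cor}\label{class}
Let $R$ be cDV and regular in codimension two. Then $\Cl(R)$ is free abelian, and
every maximal modifying module $M$ satisfies $|M|=1+\rk\Cl(R)$.
\end{cor}

\begin{proof}
By Theorem \ref{main}(2) we may take $M=R\oplus\bigoplus_{i\in I}M_i$ to be a basic
generator. Every reflexive module of rank one is modifying. Taking determinants in
Theorem \ref{main}(1), we see that the classes $\det M_i$ generate $\Cl(R)$.

Let $X$ be the model constructed in Proposition \ref{geom}. The map $X\to\Spec R$ is
an isomorphism over the regular locus, where $M$ is free. Its fibres have dimension at
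most one, so its exceptional locus has codimension at least two. Hence $X$ is normal
and $\Pic X\subseteq\Cl(X)=\Cl(R)$. The classes $\det M_i$ lie in $\Pic X$. They are
linearly independent, because their restrictions $\det T_i$ to $X_I$ are.
\end{proof}

\section{On the assumptions}

The following examples indicate the scope of the results.

\begin{enumerate}
\item Maximality does not pass to threefold sections. The ring
\[
R=\C[[u,v,a,b,c]]/(uv-a^2-b^2-c^2)
\]
is a factorial cDV singularity of dimension four. By Corollary \ref{class}, $R$ is a
maximal modifying module over itself. The section $R/(c)$ is an ordinary double point
with class group $\mathbb{Z}$, so its maximal modifying modules have two summands.
Moreover $R/(c)$ has an NCCR, while $R$ has none.

\item The map in Theorem \ref{universal}(2) need not be injective when $R$ is singular
in codimension two. Let $R=R_0$ be of type $A_1$ and $I=\{1\}$. Then $\cR$ is the three
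dimensional ordinary double point. It has infinitely many modifying modules of rank
one, whereas $R$ has two.

\item Theorem \ref{depth} fails for general Gorenstein rational singularities, even
when an NCCR exists. Let $R$ be the completed second Veronese subring of
$\C[z_0,\dots,z_3]$. Let $N$ be the completion of
$\bigoplus_jH^0(\mathbb{P}^3,\Omega^1(2j))$. The bundle $\sEnd(\Omega^1)(j)$ has
intermediate cohomology only for $j=-1$ and $j=-3$. These twists are odd, so $N$ is
modifying. But $H^1(\mathbb{P}^3,\Omega^1)\neq 0$. Hence $\Hom_R(R,N)$ has depth two,
while $\dim R-1=3$.
\end{enumerate}

\begin{thebibliography}{BIKR}

\bibitem[AI]{AI} T.~Aihara and O.~Iyama, Silting mutation in triangulated categories,
J. London Math. Soc. 85 (2012).

\bibitem[A]{A} M.~Artin, Algebraic construction of Brieskorn's resolutions,
J. Algebra 29 (1974).

\bibitem[AV]{AV} M.~Artin and J.-L.~Verdier, Reflexive modules over rational double
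points, Math. Ann. 270 (1985).

\bibitem[AG]{AG} M.~Auslander and O.~Goldman, Maximal orders, Trans. Amer. Math. Soc.
97 (1960).

\bibitem[Br]{Br} E.~Brieskorn, Singular elements of semi-simple algebraic groups,
Actes du Congr\`es International des Math\'ematiciens (Nice, 1970).

\bibitem[BIKR]{BIKR} I.~Burban, O.~Iyama, B.~Keller and I.~Reiten, Cluster tilting for
one-dimensional hypersurface singularities, Adv. Math. 217 (2008).

\bibitem[BW]{BW} D.~Burns and J.~Wahl, Local contributions to global deformations of
surfaces, Invent. Math. 26 (1974).

\bibitem[CM]{CM} C.~Curto and D.~Morrison, Threefold flops via matrix factorization,
J. Algebraic Geom. 22 (2013).

\bibitem[DK]{DK} R.~Dehy and B.~Keller, On the combinatorics of rigid objects in
2-Calabi--Yau categories, Int. Math. Res. Not. (2008).

\bibitem[El]{El} R.~Elkik, Singularit\'es rationnelles et d\'eformations, Invent.
Math. 47 (1978).

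\bibitem[En]{En} I.~Enomoto, Non-commutative crepant resolutions and stability
conditions via reduction modulo regular sequences, arXiv:2611.41485.

\bibitem[HLS]{HLS} D.~Halpern-Leistner and S.~Sam, Combinatorial constructions of
derived equivalences, J. Amer. Math. Soc. 33 (2020).

\bibitem[HH]{HH} W.~Hara and Y.~Hirano, Mutations of noncommutative crepant
resolutions in geometric invariant theory, Selecta Math. 30 (2024).

\bibitem[Hi]{Hi} H.~Hironaka, Stratification and flatness, in: Real and complex
singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[IR]{IR} O.~Iyama and I.~Reiten, Fomin--Zelevinsky mutation and tilting
modules over Calabi--Yau algebras, Amer. J. Math. 130 (2008).

\bibitem[IW1]{IW1} O.~Iyama and M.~Wemyss, Maximal modifications and Auslander--Reiten
duality for non-isolated singularities, Invent. Math. 197 (2014).

\bibitem[IW2]{IW2} O.~Iyama and M.~Wemyss, On the noncommutative Bondal--Orlov
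conjecture, J. Reine Angew. Math. 683 (2013).

\bibitem[IW3]{IW3} O.~Iyama and M.~Wemyss, Tits cone intersections and applications,
preprint.

\bibitem[Ka]{Ka} J.~Karmazyn, The length classification of threefold flops via
noncommutative algebras, Adv. Math. 343 (2019).

\bibitem[KM]{KM} S.~Katz and D.~Morrison, Gorenstein threefold singularities with
small resolutions via invariant theory for Weyl groups, J. Algebraic Geom. 1 (1992).

\bibitem[KR]{KR} B.~Keller and I.~Reiten, Cluster-tilted algebras are Gorenstein and
stably Calabi--Yau, Adv. Math. 211 (2007).

\bibitem[KZ]{KZ} S.~Koenig and B.~Zhu, From triangulated categories to abelian
categories: cluster tilting in a general framework, Math. Z. 258 (2008).

\bibitem[Mu]{Mu} T.~Murayama, A uniform treatment of Grothendieck's localization
problem, Compos. Math. 158 (2022).

\bibitem[P]{P} H.~Pinkham, Factorization of birational maps in dimension 3, Proc.
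Sympos. Pure Math. 40, Part 2 (1983).

\bibitem[SV]{SV} \v{S}.~\v{S}penko and M.~Van den Bergh, Non-commutative resolutions
of quotient singularities for reductive groups, Invent. Math. 210 (2017).

\bibitem[V1]{V1} M.~Van den Bergh, Three-dimensional flops and noncommutative rings,
Duke Math. J. 122 (2004).

\bibitem[V2]{V2} M.~Van den Bergh, Non-commutative crepant resolutions, in: The legacy
of Niels Henrik Abel, Springer, 2004.

\bibitem[V3]{V3} M.~Van den Bergh, Noncommutative crepant resolutions, an overview,
Proceedings of the International Congress of Mathematicians 2022.

\bibitem[W]{W} M.~Wemyss, Flops and clusters in the homological minimal model
programme, Invent. Math. 211 (2018).

\bibitem[ZZ]{ZZ} Y.~Zhou and B.~Zhu, Maximal rigid subcategories in 2-Calabi--Yau
triangulated categories, J. Algebra 348 (2011).

\end{thebibliography}

\end{document}
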